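\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Br}{\operatorname{Br}}
\renewcommand{\d}{\,{\rm d}}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[teo]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Extension estimates for arbitrary convex hypersurfaces]
{On affine Fourier extension estimates for arbitrary convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B10, 52A20}
\keywords{Fourier extension theory, affine surface measure, convolution of singular measures, comparison principle, Macbeath regions.}

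\begin{abstract}
Let $K\subset\R^n$, $n\geq3$, be a convex body of unit volume, and equip its boundary with affine surface measure. We prove that the Fourier extension operator maps $L^\infty(\partial K)$ to $L^q(\R^n)$ for every $q>2(n+2)/n$, with a bound that depends only on $n$ and $q$. No smoothness, finite type, symmetry or multiplicity hypothesis is made. This solves the bounded-data form of the universal restriction problem for convex hypersurfaces at the Tomas--Stein exponent, and throughout the larger range of Tao's theorem for the paraboloid. The main tool is a discretized comparison principle for convolutions, in which the paraboloid is extremal, up to a logarithm, among all convex graphs.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

It is expected that Fourier extension inequalities hold uniformly over all convex hypersurfaces, once surface measure is replaced by its affine invariant counterpart. This paper has three goals. The first is to prove such a uniform inequality for bounded data, in every dimension and beyond the Tomas--Stein exponent. The second is to extend a comparison principle for convolutions from perturbed paraboloids to all convex graphs. The third is to derive space-time estimates for dispersion relations about which one knows only convexity and a lower bound on the Hessian determinant.\\

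\noindent We fix $n\geq3$, set $\alpha:=\frac{n-1}{n+1}$, and define the Fourier transform of a finite measure by
\[\widehat\nu(x)=\int_{\R^n}e^{-i\langle x,y\rangle}\d\nu(y).\]
Let $K\subset\R^n$ be a convex body, that is, a compact convex set with nonempty interior. By Alexandrov's theorem, $\partial K$ has a Gaussian curvature $\kappa$ almost everywhere. The {\it affine surface measure} of $K$ is
\[\d\mu_K=\kappa^{\frac1{n+1}}\d\mathcal H^{n-1}|_{\partial K}.\]
The universal restriction problem, studied by Carbery and Ziesler \cite{CZ}, asks for which $q$ the inequality
\begin{equation}\label{universal}
\|\widehat{f\mu_K}\|_{L^q(\R^n)}\leq C_{n,q}\|f\|_{L^s(\mu_K)},\qquad s'=\alpha q,
\end{equation}
holds with a constant independent of $K$. The sphere shows that $q>\frac{2n}{n-1}$ is necessary. By H\"older's inequality and the affine isoperimetric inequality $\mu_K(\partial K)\lesssim|K|^\alpha$, estimate \eqref{universal} implies its bounded-data form
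\begin{equation}\label{bounded}
\|\widehat{f\mu_K}\|_{L^q(\R^n)}\leq C_{n,q}\,|K|^{\alpha-\frac1q}\,\|f\|_{L^\infty(\mu_K)}.
\end{equation}
Both inequalities are affine invariant.

\noindent In the plane, the problem was solved by Sj\"olin \cite{Sj}; see Fraccaroli \cite{Fr} for curves that are not $C^2$. In higher dimensions, uniform estimates have been obtained for classes of surfaces of revolution \cite{Ob04,CKZ,Sh,St} and for homogeneous polynomial graphs in $\R^3$ \cite{CKZ2}. Oberlin \cite{Ob12} treated general hypersurfaces for $q>4$, with a constant that depends on certain multiplicity bounds. For a fixed smooth hypersurface with positive curvature, Tao \cite{T03} reached the range $q>\frac{2(n+2)}n$, and larger ranges are now available; see \cite{BG,Gu18}, and the preprint \cite{OAI} for $n=3$. The constants in those results depend on the smoothness of the hypersurface and on a lower bound for its curvature. We know of no earlier estimate with $q<4$ that covers all convex hypersurfaces in some dimension $n\geq3$. Our main result is the following.

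\begin{teo}\label{main}
Let $n\geq3$ and $q>\frac{2(n+2)}{n}$. Then inequality \eqref{bounded} holds for every convex body $K\subset\R^n$ and every $f\in L^\infty(\mu_K)$, with a constant that depends only on $n$ and $q$.
\end{teo}

\noindent The range is $q>\frac{10}3$ in $\R^3$ and $q>3$ in $\R^4$. In every dimension it contains the Tomas--Stein exponent $\frac{2(n+1)}{n-1}$ in its interior. We do not prove the stronger inequality \eqref{universal}, and we do not reach the exponents $\frac{2n}{n-1}<q\leq\frac{2(n+2)}n$.

\noindent The proof follows the broad--narrow scheme of Bourgain and Guth \cite{BG}. Each part of that scheme normally relies on smoothness and curvature, and has to be replaced by an argument that uses convexity alone. The steps are these:
\begin{itemize}
\item The caps of $K$ of a given width are covered by convex sets whose number and total volume are essentially no larger than for the ball.
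\item The part of $\partial K$ with normals close to a subspace is decoupled into such sets, by means of a bound for a convolution.
\item Off a set of small affine measure, $\partial K$ is shown to lie on convex perturbations of paraboloids.
\item This and a Loomis--Whitney inequality for Lipschitz graphs control the interaction of transverse pieces on all of $\R^n$.
\item Each convex set from the first step is rescaled to unit size, which closes an induction over the class of all convex bodies.
\end{itemize}

\noindent The second step comes from an idea of Oliveira e Silva and Quilodr\'an \cite{OQ}. Suppose that $\vphi-|\cdot|^2$ is strictly convex. They study the level sets of the second difference
\[D_\xi(h):=\vphi(\xi+h)+\vphi(\xi-h)-2\vphi(\xi),\]
which they call ellipsoids, and use the monotonicity of $\nabla\vphi$ to show that the twofold convolution of projection measure on the graph of $\vphi$ is dominated by the one on the paraboloid. An $L^4$ estimate then follows from the Cauchy--Schwarz inequality, as in \cite{Fo}. No such comparison of measures is possible for a graph with flat parts. We show that it survives for every convex graph if the measure is replaced by a count of boxes, and the boxes are built from the same ellipsoids.

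\begin{define}\label{defbox}
Let $A\geq1$ and $0<\delta\leq\frac12$, and let $\vphi:\R^m\to\R$ be convex and $A$-Lipschitz. The {\bf solid ellipsoid} at $\xi\in\R^m$ is
\[\E(\xi):=\{h\in\R^m:|h|\leq1,\ D_\xi(h)\leq\delta\}.\]
Given an affine function $\ell$ that supports $\vphi$ at $\xi$, the {\bf box} at $\xi$ is
\[\theta:=\{(\eta,\tau)\in\R^{m+1}:\eta-\xi\in\tfrac1{16}\E(\xi),\ |\tau-\ell(\eta)|\leq8A\delta\}.\]
It is a centrally symmetric convex body, and $t\theta$ denotes its dilate about its center.
\end{define}

\begin{teo}\label{comparison}
Let $m\geq1$, and let $A,\delta,\vphi$ be as in Definition \ref{defbox}. There exist boxes $\theta_1,\dots,\theta_J$ with the following properties, in which the implicit constants depend only on $m$ and $A$.
\begin{itemize}
\item[(a)] Each $\theta_j$ meets $O(1)$ of the other boxes, and the sets $\frac14\theta_j$ cover
\[\mathcal N:=\{(\xi,\tau):|\xi|\leq A,\ |\tau-\vphi(\xi)|\leq A\delta\}.\]
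\item[(b)] $J\lesssim\delta^{-\frac m2}\log\frac1\delta$.
\item[(c)] $\sum_{i,j}\one_{\theta_i+\theta_j}\lesssim\delta^{-\frac{m-1}2}\log\frac1\delta$ at every point of $\R^{m+1}$.
\end{itemize}
\end{teo}

\noindent Apart from the logarithms, the bounds in (b) and (c) are attained by the paraboloid. For $m=1$, part (c) is a version of the classical $L^4$ biorthogonality, which Seeger and Ziesler \cite{SZ} developed for general convex curves.\\

\noindent Theorem \ref{main} also gives information about the unweighted operator, that is, about solutions of the dispersive equation with symbol $\psi$. Here $H(\psi)$ is the Hessian in the sense of Alexandrov.

\begin{cor}\label{dispersive}
Let $\Omega\subset\R^{n-1}$ be bounded, open and convex, and let $\psi:\Omega\to[0,h]$ be a convex function with $\det H(\psi)\geq1$ almost everywhere. If $q>\frac{2(n+2)}n$, then
\[\Big\|\int_\Omega f(\xi)e^{-i(\langle x,\xi\rangle+t\psi(\xi))}\d\xi\Big\|_{L^q_{x,t}(\R^n)}\lesssim_{n,q}(h|\Omega|)^{\alpha-\frac1q}\|f\|_{L^\infty(\Omega)}.\]
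\end{cor}

\noindent No bound on the individual eigenvalues of $H(\psi)$ is needed.\\

\noindent{\bf Overview.} Section \ref{sec:caps} contains the reduction to graphs and the covering of caps. In Section \ref{sec:comparison} we prove Theorem \ref{comparison} and deduce a decoupling inequality. Section \ref{sec:transverse} treats transverse pieces. Theorem \ref{main} and its consequences are proved in Section \ref{sec:proof}.\\

\noindent{\bf Notation.} We write $B_r(x)$ for the closed ball of radius $r$ about $x$, and $B_r=B_r(0)$. A function has {\it spectrum} in a set $X$ if it is the Fourier transform of a distribution supported in $X$, and Fourier multipliers act on that distribution. Implicit constants may depend on $n$, and on other parameters only as indicated. We set $w(x)=(1+|x|)^{-n-1}$. We also fix a Schwartz function $\omega\geq0$ on $\R^n$ with spectrum in $B_{1/4}$ and with $\omega\geq1$ on $B_3$.

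\section{On scaling and caps}\label{sec:caps}

\subsection{Reduction to graphs}\label{sec:graphs}
We use three standard facts; see \cite[\S10.5]{Sc} and \cite[Chapter 4]{Vi}. First, for an invertible affine map $T$,
\begin{equation}\label{covariance}
\mu_{TK}(TE)=|\det T|^\alpha\mu_K(E).
\end{equation}
Second, where $\partial K$ is the graph of a convex function $\psi$, we have $\d\mu_K=\rho(\xi)\d\xi$ with $\rho:=(\det H(\psi))^{\frac1{n+1}}$. Third, for Borel sets $E$,
\begin{equation}\label{MA}
\int_E\rho^{n+1}\d\xi\leq|\partial\psi(E)|,
\end{equation}
where $\partial\psi$ is the subdifferential.

\noindent Call $K$ {\it normalized} if $B_1\subset K\subset B_n$. By John's theorem, every convex body is an affine image of a normalized one. Call $\psi:\R^{n-1}\to\R$ {\it admissible} if it is convex and $\sqrt n$-Lipschitz. Let $U$ denote the ball $B_n$ of $\R^{n-1}$. For admissible $\psi$ and bounded $f$, set
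\[\mathcal Tf(x):=\int_Uf(\xi)e^{-i\langle x,(\xi,\psi(\xi))\rangle}\rho(\xi)\d\xi.\]
By \eqref{MA} and H\"older's inequality,
\begin{equation}\label{rho}
\|\rho\|_{L^1(U)}+\|\rho\|_{L^2(U)}\lesssim1.
\end{equation}

\noindent Let $K$ be normalized. Almost every boundary point has a unique outer unit normal $u$, and some coordinate of $u$ has modulus at least $1/\sqrt n$. This splits $\partial K$, up to a null set, into $2n$ Borel pieces. After permuting and reflecting the coordinates, we have $u_n\leq-1/\sqrt n$ on a given piece. Let $\psi$ be the supremum of all affine functions with slope at most $\sqrt n$ whose epigraph contains $K$. Then $\psi$ is admissible, and $K$ lies in its epigraph. At a point of the piece the tangent plane has slope at most $\sqrt{n-1}$, so $\partial K$ coincides with the graph of $\psi$ near that point. The contribution of the piece to $\widehat{f\mu_K}$ therefore has the form $\mathcal Tf$, where $f$ vanishes outside a set $E\subset U$ on which $\psi$ is differentiable. In particular, $\mu_K(\partial K)\lesssim1$.

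\subsection{Counting Macbeath regions}
For an interior point $x$ of a convex body $K\subset\R^m$, let
\[M(x)=M_K(x):=(K-x)\cap(x-K),\]
and let $\|\cdot\|_x$ be the norm with unit ball $M(x)$. The sets $x+cM(x)$ are called Macbeath regions. Results like those of this subsection are well known in convex geometry \cite{ELR,BL,AFM}, and we prove the versions that we need. We use the classical fact that, if $a$ is the centroid of a convex body $Q\subset\R^m$, then
\begin{equation}\label{centroid}
a-\tfrac1m(Q-a)\subset Q.
\end{equation}

\begin{lemma}\label{macbeath}
Let $x,y$ be interior points of $K$.
\begin{itemize}
\item[(a)] $M(x)\subset(1+\|x-y\|_y)M(y)$.
\item[(b)] If $0<c\leq\frac1{16}$ and $x+cM(x)$ meets $y+cM(y)$, then $M(x)\subset2M(y)$ and $x\in y+3cM(y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $t=\|x-y\|_y>0$. Then $y'=y+(y-x)/t\in K$ and $y=\frac1{1+t}x+\frac t{1+t}y'$. Hence $y+\frac1{1+t}M(x)\subset K$, and (a) follows because $M(x)$ is symmetric. For (b), let $z$ be a common point. Then $(1-c)M(x)\subset M(z)$, and $M(z)\subset(1+c)M(y)$ by (a). Both claims follow.
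\end{proof}

\begin{lemma}\label{count}
Let $K\subset\R^m$ be a convex body of diameter at most $A$ that contains a ball of radius $1/A$. Let $0<c\leq\frac1{16}$ and $0<\delta\leq\frac12$. If $x_1,\dots,x_N\in K$ are at distance at least $\delta$ from $\partial K$, and the sets $x_j+cM(x_j)$ are pairwise disjoint, then
\[N\lesssim_{m,A,c}\delta^{-\frac{m-1}2}\log\tfrac1\delta.\]
\end{lemma}

\begin{proof}
The argument adapts a device of Dudley \cite{Du}. We may assume that $B_{1/A}\subset K\subset B_A$. It suffices to show that $O(t^{-\frac{m-1}2})$ of the points satisfy $t\leq\dist(x_j,\partial K)<2t$. This is clear by volume considerations if $t\gtrsim1$, so let $t$ be small.

Let $x$ be such a point, and let $a$ be the centroid of the polar body
\[Q=\{p:\langle p,y-x\rangle\leq1\text{ for all }y\in K\}.\]
Note that $\|h\|_x=\max_{p\in Q}|\langle p,h\rangle|$. For $p\in Q$ and $y\in K$, inclusion \eqref{centroid} gives $\langle(m+1)a-p,y-x\rangle\leq m$. Therefore
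\begin{equation}\label{onefunctional}
\|y-x\|_x\leq m+(m+1)|\langle a,y-x\rangle|,\qquad y\in K.
\end{equation}
We have $Q\subset B_{1/t}$, and some $p\in Q$ satisfies $|p|\geq\frac1{2t}$. Since $B_{1/A}\subset K$, this $p$ satisfies $\langle p,x\rangle\geq|p|/A-1$. Taking $y=0$ in \eqref{onefunctional}, we find that $|a|\simeq1/t$. Thus the unit vector $u=a/|a|$ satisfies
\begin{equation}\label{almostnormal}
\langle u,y-x\rangle\leq Ct,\qquad y\in K.
\end{equation}
It follows that $z=x+u$ lies in the shell $\{1-Ct\leq\dist(\cdot,K)\leq1\}$. By Steiner's formula, the $\sqrt t$-neighborhood of this shell has volume $O(\sqrt t)$. The shell is therefore covered by $O(t^{-\frac{m-1}2})$ sets of diameter $\sqrt t$.

Suppose that the points $z_i,z_j$ associated with $x_i,x_j$ lie in the same set. Expanding $|z_i-z_j|^2\leq t$ yields
\[\langle u_i,x_i-x_j\rangle+\langle u_j,x_j-x_i\rangle\leq t/2.\]
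Each summand is at least $-Ct$ by \eqref{almostnormal}, so each is $O(t)$ in absolute value. By \eqref{onefunctional}, both $\|x_j-x_i\|_{x_i}$ and $\|x_i-x_j\|_{x_j}$ are $O(1)$. Lemma \ref{macbeath}(a) then shows that $x_j+cM(x_j)$ is contained in $x_i+C'M(x_i)$ and has comparable volume. For fixed $i$, disjointness leaves only $O(1)$ values of $j$.
\end{proof}

\noindent A {\it cap of width} $t$ is a set of the form $\{y\in K:\langle u,y\rangle\geq\max_K\langle u,\cdot\rangle-t\}$ with $|u|=1$.

\begin{cor}\label{caps}
Let $K\subset\R^n$ be normalized and $0<t\leq\frac12$. There exist $N\lesssim t^{-\frac{n-1}2}\log\frac1t$ open convex sets $O_l$ such that every cap of width $t$ is contained in one of them, and such that the convex bodies $P_l=K\cap\overline{O_l}$ satisfy
\begin{equation}\label{capsum}
\sum_l|P_l|^a\lesssim t^{a-(1-a)\frac{n-1}2}\log\tfrac1t,\qquad0<a\leq1.
\end{equation}
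\end{cor}

\begin{proof}
Let $\mathcal C$ be a cap of width $t$ with centroid $x$. By \eqref{centroid}, $\mathcal C\subset x+nM(x)$. The cap contains a copy of $K$ scaled by $\frac t{2n}$ about a point of support, and hence a ball of that radius. Thus $M(x)$ contains a ball of radius $\gtrsim t$, so that $\dist(x,\partial K)\gtrsim t$. By symmetry, $x+M(x)$ is contained in a cap of width $2t$.

Choose a maximal family of such centroids $x_l$ for which the sets $x_l+\frac1{16}M(x_l)$ are disjoint. Lemma \ref{count} bounds their number. Let $O_l$ be the interior of $x_l+(2n+2)M(x_l)$. By maximality and Lemma \ref{macbeath}(b), every cap of width $t$ lies in some $O_l$. The disjoint sets above lie within distance $2t$ of $\partial K$, so $\sum_l|P_l|\lesssim\sum_l|M(x_l)|\lesssim t$. H\"older's inequality now gives \eqref{capsum}.
\end{proof}

\section{A comparison result}\label{sec:comparison}

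In this section $m,A,\delta,\vphi$ are as in Definition \ref{defbox}, and implicit constants may depend on $m$ and $A$. The function $D_\xi$ is convex and even, and it vanishes at the origin. Hence $D_\xi(th)\leq tD_\xi(h)$ for $0\leq t\leq1$, and $\E(\xi)$ is a symmetric convex body containing $B_{\delta/(2A)}$.

\begin{lemma}\label{slow}
Let $\ell$ support $\vphi$ at $\xi$.
\begin{itemize}
\item[(a)] If $0\leq t\leq1$, then $0\leq\vphi-\ell\leq t\delta$ on $\xi+t\E(\xi)$.
\item[(b)] If $\eta-\xi\in\frac1{16}\E(\xi)$, then $\frac14\E(\xi)\subset\E(\eta)\subset4\E(\xi)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds because $D_\xi(h)$ is the sum of the two nonnegative numbers $(\vphi-\ell)(\xi\pm h)$. Suppose next that $\eta-\xi$ and $h$ belong to $\frac14\E(\xi)$. By (a), $(\vphi-\ell)(\eta\pm h)\leq\delta/2$, and so $D_\eta(h)\leq\delta$. Thus $\eta-\xi\in\frac14\E(\xi)$ implies $\frac14\E(\xi)\subset\E(\eta)$. Under the hypothesis of (b) we then have $\xi-\eta\in\frac14\E(\eta)$, and the same implication gives the other inclusion.
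\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
Let $c_0=2^{-11}$. Choose a maximal family of points $\xi_j\in B_A$ for which the sets $\xi_j+c_0\E(\xi_j)$ are pairwise disjoint. Let $\theta_j$ be a box at $\xi_j$, and let $U_j=\xi_j+\frac1{16}\E(\xi_j)$ be its base.

If $\xi\in B_A$, then $\xi+c_0\E(\xi)$ meets some $\xi_j+c_0\E(\xi_j)$. Two applications of Lemma \ref{slow}(b) give $\E(\xi)\subset16\E(\xi_j)$, whence $\xi-\xi_j\in17c_0\E(\xi_j)\subset\frac1{64}\E(\xi_j)$. Together with Lemma \ref{slow}(a), this shows that the sets $\frac14\theta_j$ cover $\mathcal N$. We also have
\begin{equation}\label{localfinite}
\#\{j:U_j\cap(z+\tfrac1{16}\E(z))\neq\emptyset\}\lesssim1,\qquad z\in\R^m.
\end{equation}
Indeed, for such $j$ we have $\frac1{16}\E(z)\subset\E(\xi_j)\subset16\E(z)$. The disjoint sets $\xi_j+c_0\E(\xi_j)$ therefore lie in $z+C\E(z)$ and have volume $\gtrsim|\E(z)|$. Taking $z=\xi_i$ completes the proof of (a).

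For (b), consider the convex body
\[K'=\{(\xi,\tau):|\xi|\leq A+1,\ \vphi(\xi)\leq\tau\leq\vphi(0)+A(A+1)+2\},\]
which contains a unit ball and has diameter $O(1)$. The points $x_j=(\xi_j,\vphi(\xi_j)+\delta/2)$ lie in $K'$, at distance $\gtrsim\delta$ from its boundary. If $(h,t)\in M_{K'}(x_j)$, then $D_{\xi_j}(h)\leq\delta$ and $|h|\leq A+1$, so that $h\in(A+1)\E(\xi_j)$. The sets $x_j+\frac{c_0}{A+1}M_{K'}(x_j)$ are thus pairwise disjoint, and (b) follows from Lemma \ref{count} in dimension $m+1$.

For (c), fix $(\zeta,s)\in\R^{m+1}$ and consider the even convex function
\[\Gamma(y):=\vphi(\zeta/2+y)+\vphi(\zeta/2-y)-s.\]
On each box, $|\tau-\vphi(\xi)|\leq9A\delta$. Consequently, if $(\zeta,s)\in\theta_i+\theta_j$, then there is a point $y$ of the set
\[Y:=\{y:|y|\leq A+1,\ |\Gamma(y)|\leq18A\delta\}\]
such that $\zeta/2+y\in U_i$ and $\zeta/2-y\in U_j$. We may assume that $Y\neq\emptyset$, and we compare $Y$ with the solid ellipsoid
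\[Z:=\{y:|y|\leq A+2,\ \Gamma(y)\leq20A\delta\}.\]
Since $\Gamma$ is $2A$-Lipschitz, $B_\delta(y)\subset Z$ for every $y\in Y$. Thus $Z$ is a symmetric convex body, and $Y\subset(1-c\delta)Z$ for some $c\gtrsim1$. After a linear change of variables we have $B_1\subset Z\subset B_{\sqrt m}$, and then $Y$ is at distance at least $c\delta$ from $\partial Z$. Macbeath regions are unaffected by this change. Apply Lemma \ref{count} in dimension $m$ to a maximal disjoint family of regions centered in $Y$, and then use Lemma \ref{macbeath}(b). We obtain points $y_1,\dots,y_N\in Y$ with
\begin{equation}\label{ringcover}
N\lesssim\delta^{-\frac{m-1}2}\log\tfrac1\delta,\qquad Y\subset\bigcup_{\nu=1}^N\Big(y_\nu+\tfrac1{16\cdot76A}M_Z(y_\nu)\Big).
\end{equation}
Now let $y\in Y$ and $h\in M_Z(y)$. Then $|h|\leq A+2$, and
\[D_{\zeta/2+y}(h)+D_{\zeta/2-y}(h)=\Gamma(y+h)+\Gamma(y-h)-2\Gamma(y)\leq76A\delta.\]
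Both terms on the left are nonnegative, so $M_Z(y)\subset76A\,\E(\zeta/2\pm y)$. Hence, for each pair $(i,j)$ under consideration, there is a $\nu$ such that $U_i$ meets $z+\frac1{16}\E(z)$ for $z=\zeta/2+y_\nu$, and $U_j$ meets the corresponding set for $z=\zeta/2-y_\nu$. By \eqref{localfinite}, each $\nu$ accounts for $O(1)$ pairs. Part (c) now follows from \eqref{ringcover}.
\end{proof}

\noindent The Cauchy--Schwarz inequality converts this bound into a decoupling estimate.

\begin{prop}\label{decoupling}
Let $\pi:\R^n\to\R^{m+1}$ be a linear surjection and $2\leq q\leq4$. There exist Fourier multiplier operators $T_1,\dots,T_J$ on $\R^n$, with symbols supported in the sets $\pi^{-1}(\theta_j)$, such that the following hold for Schwartz functions $G$.
\begin{itemize}
\item[(a)] $\sum_j\|T_jG\|_q^q\lesssim\|G\|_q^q$.
\item[(b)] If $G$ has spectrum in $\pi^{-1}(\mathcal N)$, then
\[\|G\|_q^q\lesssim\delta^{-\frac{(2m-1)(q-2)}4}\big(\log\tfrac1\delta\big)^2\sum_j\|T_jG\|_q^q.\]
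\end{itemize}
The implicit constants do not depend on $\pi$.
\end{prop}

\begin{proof}
For a convex body $\theta$ symmetric about the origin, the function $|\frac12\theta|^{-1}\one_{\frac32\theta}\ast\one_{\frac12\theta}$ takes values in $[0,1]$, equals $1$ on $\theta$, and is supported in $2\theta$. By Cauchy--Schwarz and Plancherel, its Fourier transform has $L^1$ norm $O(1)$. Let $\beta_j$ and $\tilde\beta_j$ be the translates of such functions that are adapted to $\frac14\theta_j$ and $\frac12\theta_j$, respectively, and put
\[\chi_j=\beta_j\prod_{i<j}(1-\beta_i).\]
By Theorem \ref{comparison}(a), only $O(1)$ factors of the product matter, so $\|\widehat{\chi_j}\|_1\lesssim1$. Moreover $\sum_j\chi_j\leq1$, with equality on $\mathcal N$.

Let $T_j$ and $\tilde T_j$ have symbols $\chi_j\circ\pi$ and $\tilde\beta_j\circ\pi$. These operators are convolutions with measures of total variation $O(1)$. Part (a) follows by interpolating between the exponents $2$ and $\infty$.

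Given functions $G_j$, let $H_j=\tilde T_jG_j$. Since the boxes have bounded overlap, $\|\sum_jH_j\|_2^2\lesssim\sum_j\|G_j\|_2^2$. The product $H_iH_j$ has spectrum in $\pi^{-1}(\theta_i+\theta_j)$. Plancherel's theorem, Cauchy--Schwarz and Theorem \ref{comparison}(b),(c) therefore yield
\[\Big\|\sum_jH_j\Big\|_4^4\lesssim\delta^{-\frac{m-1}2}\log\tfrac1\delta\sum_{i,j}\|H_iH_j\|_2^2\lesssim\delta^{-\frac{2m-1}2}\big(\log\tfrac1\delta\big)^2\sum_j\|G_j\|_4^4.\]
Interpolate between these two bounds for the linear map $(G_j)\mapsto\sum_j\tilde T_jG_j$, and take $G_j=T_jG$. Since $G=\sum_j\tilde T_jT_jG$, part (b) follows.
\end{proof}

\section{Interaction between transverse pieces}\label{sec:transverse}

For admissible $\psi$, define $\mathcal If:=|\mathcal Tf|^2\ast w$. The aim of this section is the following estimate, which holds on all of $\R^n$.

\begin{prop}\label{broad}
Let $2\leq k\leq n$, $q>\frac{2k}{k-1}$ and $\vartheta>0$. There exists $\gamma=\gamma(n,k,q,\vartheta)>0$ with the following property. Let $\psi$ be admissible, and let $v_1,\dots,v_k\in B_{\sqrt n}\subset\R^{n-1}$ be such that the vectors $\nu_i=(-v_i,1)$ satisfy $|\nu_1\wedge\dots\wedge\nu_k|\geq\vartheta$. Let $E_i\subset U$ be Borel sets on which $\psi$ is differentiable and $|\nabla\psi-v_i|\leq\gamma$. If $|f_i|\leq\one_{E_i}$, then
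\[\int_{\R^n}\min_{1\leq i\leq k}(\mathcal If_i)^{q/2}\d x\lesssim_{q,\vartheta}1.\]
\end{prop}

\subsection{Approximation by perturbed paraboloids}
A general convex graph offers no Fourier decay. The next lemma recovers some decay after a set of small affine measure is discarded. For related Lusin-type results, see \cite{SW,AH}.

\begin{lemma}\label{lusin}
Let $\psi$ be admissible and $L\geq1$. There exist a Borel set $\mathcal G\subset U$ and a function $\Psi:\R^{n-1}\to\R$ such that:
\begin{itemize}
\item[(a)] $\Psi=\psi$ on $\mathcal G$, and $\int_{U\setminus\mathcal G}\rho\lesssim L^{-\frac1{n+1}}$.
\item[(b)] $\Psi-\frac cL|\cdot|^2$ is convex for some $c=c(n)>0$, and $\Psi$ is $O(1)$-Lipschitz on $U$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\phi(v)=\max_{\xi\in U}(\langle v,\xi\rangle-\psi(\xi))$ is convex and $n$-Lipschitz. Hence $\Delta\phi$ is a positive measure with $\Delta\phi(B_r(v))\lesssim r^{n-2}$. Call $v$ {\it good} if $\Delta\phi(B_r(v))\leq Lr^{n-1}$ for all $0<r\leq1$. By the weak type inequality for the Hardy--Littlewood maximal function, the points of $B_{\sqrt n}$ that are not good form a set of measure $O(1/L)$. Let $\mathcal G$ consist of those $\xi\in U$ at which $\psi$ is differentiable and $\nabla\psi(\xi)$ is good. The integral bound in (a) follows from \eqref{MA} and H\"older's inequality.

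Let $\xi\in\mathcal G$ and $v=\nabla\psi(\xi)$. Then $\phi(v)=\langle v,\xi\rangle-\psi(\xi)$, and
\[b(z):=\phi(v+z)-\phi(v)-\langle z,\xi\rangle\]
is a nonnegative convex function vanishing at the origin. Its mean over the sphere $|z|=r$ is a constant multiple of $\int_0^rt^{2-n}\Delta\phi(B_t(v))\d t$, which is $O(Lr^2)$ for every $r>0$. By Jensen's inequality, $b(z)$ is at most the mean of $b$ over $B_{|z|}(z)\subset B_{2|z|}$. It follows that $b(z)\leq CL|z|^2$. For $\eta\in U$ and every $z$, we obtain
\begin{align*}
\psi(\eta)&\geq\langle v+z,\eta\rangle-\phi(v+z)\\
&\geq\psi(\xi)+\langle v,\eta-\xi\rangle+\langle z,\eta-\xi\rangle-CL|z|^2.
\end{align*}
Optimizing in $z$ gives
\[\psi(\eta)\geq\psi(\xi)+\langle\nabla\psi(\xi),\eta-\xi\rangle+\tfrac cL|\eta-\xi|^2,\qquad\eta\in U.\]
For $\eta\in\R^{n-1}$, let $\Psi(\eta)$ be the supremum of the right-hand side over $\xi\in\mathcal G$. If $\mathcal G$ is empty, take $\Psi=\frac cL|\cdot|^2$. This function has the required properties.
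\end{proof}

\begin{lemma}\label{sparse}
Let $\Psi$ be as in Lemma \ref{lusin}, let $\|h\|_{L^2(U)}\lesssim1$, and put
\[F(x)=\int_Uh(\xi)e^{-i\langle x,(\xi,\Psi(\xi))\rangle}\d\xi,\qquad g=|F|^2\ast w.\]
Let $R\geq1$ and $S\geq4R$. Suppose that $Z\subset\R^n$ is finite, and that $\#(Z\cap B_S(z))\leq b$ for every $z\in Z$. Then
\[\sum_{z\in Z}\int_{\R^n}\omega\Big(\frac{x-z}R\Big)g(x)\d x\lesssim bR+(\#Z)R^n(L/S)^{1/2}.\]
\end{lemma}

\begin{proof}
Let $\sigma$ be projection measure on the graph of $\Psi$ over $U$. We claim that $|\widehat\sigma(x)|\lesssim(L/|x|)^{1/2}$ for $|x|\geq1$. If $|x_n|\geq c'|x|$, apply van der Corput's second derivative test on parallel segments of $U$. If $|x_n|<c'|x|$ with $c'$ small, then along segments parallel to $(x_1,\dots,x_{n-1})$ the phase has a monotone derivative of size $\gtrsim|x|$, and the first derivative test applies. Both tests extend to nonsmooth convex phases by mollification.

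Let $V_z$ be the operator $h\mapsto\one_{B_R(z)}F$, from $L^2(U)$ to $L^2(\R^n)$. Plancherel's theorem on horizontal hyperplanes gives $\|V_z\|^2\lesssim R$. The operator $V_zV_{z'}^*$ has kernel $\widehat\sigma(x-x')$ on $B_R(z)\times B_R(z')$, so its norm is $O(R^n(L/S)^{1/2})$ when $|z-z'|>S$. By Schur's test,
\[\sum_{z\in Z}\int_{B_R(z)}|F|^2\lesssim\max_{z}\sum_{z'}\|V_zV_{z'}^*\|\lesssim bR+(\#Z)R^n(L/S)^{1/2}.\]
The same bound holds for every translate of $Z$. Since $w$ is integrable and $\omega(\cdot/R)\lesssim\one_{B_R}\ast R^{-n}w(\cdot/R)$, averaging over translates finishes the proof.
\end{proof}

\subsection{A Loomis--Whitney inequality}
The next lemma is a form of the multilinear restriction theorem of Bennett, Carbery and Tao \cite{BCT} that applies to Lipschitz graphs with small constant. The induction on scales is modelled on those of Guth \cite{Gu15} and Bejenaru \cite{Be}.

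\begin{lemma}\label{LW}
Let $2\leq k\leq n$ and $\eps>0$. There exists $\gamma_0=\gamma_0(n,\eps)>0$ with the following property. If $\Lambda,R\geq1$, and $g_1,\dots,g_k\geq0$ are integrable functions such that $g_i$ has spectrum in
\[X_i(R):=\{\zeta\in\R^n:|\zeta|\leq\Lambda+R^{-1},\ |\zeta_i|\leq\gamma_0|\zeta|+R^{-1}\},\]
then
\[\int_{\R^n}\prod_{i=1}^kg_i^{\frac1{k-1}}\lesssim_{\eps,\Lambda}R^{\eps-\frac k{k-1}}\prod_{i=1}^k\|g_i\|_1^{\frac1{k-1}}.\]
\end{lemma}

\begin{proof}
Let $\gamma_0\leq\frac14$. For $R\geq\gamma_0$, let $\mathcal K(R)$ be the best constant in the inequality with $R^{-\frac k{k-1}}$ in place of $R^{\eps-\frac k{k-1}}$. By the inequalities of H\"older and Bernstein, $\mathcal K(R)\lesssim_{\Lambda,\gamma_0}1$ for $\gamma_0\leq R\leq1$. It suffices to prove that
\begin{equation}\label{step}
\mathcal K(R)\leq C_n\mathcal K(\gamma_0R),\qquad R>1,
\end{equation}
for we may then choose $\gamma_0$ with $C_n\leq\gamma_0^{-\eps}$ and iterate.

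Put $r=\gamma_0R$ and $\omega_y=\omega((\cdot-y)/r)$. The function $\omega_yg_i$ is nonnegative and has spectrum in $X_i(r)$. Let $G_i(y)=\int\omega_yg_i$, so that $\|G_i\|_1\simeq r^n\|g_i\|_1$. Then
\begin{align}
\int\prod_ig_i^{\frac1{k-1}}&\simeq r^{-n}\iint\prod_i(\omega_yg_i)^{\frac1{k-1}}\d x\d y\notag\\
&\leq\mathcal K(r)\,r^{-n-\frac k{k-1}}\int\prod_iG_i^{\frac1{k-1}}\d y.\label{localize}
\end{align}
The spectrum of $G_i$ lies in $X_i(R)\cap B_{1/(4r)}$, where $|\zeta_i|\leq2/R$. Bernstein's inequality in one variable gives $\sup_{y_i}G_i\lesssim R^{-1}\int G_i\d y_i$. Write $y=(y',y'')\in\R^k\times\R^{n-k}$ and $\bar G_i(y'')=\int G_i\d y'$. The classical Loomis--Whitney inequality in $\R^k$ yields
\[\int\prod_iG_i^{\frac1{k-1}}\d y'\lesssim R^{-\frac k{k-1}}\prod_i\bar G_i(y'')^{\frac1{k-1}}.\]
Since $\bar G_i$ has spectrum in $B_{1/r}$, we have $\|\bar G_i\|_{k/(k-1)}\lesssim r^{-\frac{n-k}k}\|G_i\|_1$. By H\"older's inequality in $y''$,
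\[\int\prod_iG_i^{\frac1{k-1}}\d y\lesssim R^{-\frac k{k-1}}\,r^{-\frac{n-k}{k-1}+\frac{nk}{k-1}}\prod_i\|g_i\|_1^{\frac1{k-1}}.\]
The powers of $r$ here and in \eqref{localize} cancel, and \eqref{step} follows.
\end{proof}

\noindent We remove the factor $R^\eps$ by covering a level set with sparse families of balls, following Tao \cite{T99}.

\begin{proof}[Proof of Proposition \ref{broad}]
Fix $q_0$ with $\frac{2k}{k-1}<q_0<q$. By \eqref{rho}, $\mathcal If_i\lesssim1$. It is therefore enough to show that, for all sufficiently small $\la>0$,
\begin{equation}\label{level}
|\{x:\min_i\mathcal If_i(x)>\la^2\}|\lesssim\la^{-q_0}.
\end{equation}
The threshold for $\la$ and the implicit constants may depend on $q_0$ and $\vartheta$.

Apply Lemma \ref{lusin} with $L=\la^{-2(n+1)}$, and put $g_i=\mathcal I(f_i\one_{\mathcal G})$. Since $|\mathcal T(f_i\one_{U\setminus\mathcal G})|\lesssim\la^2$, the set in \eqref{level} is contained in
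\[\Omega:=\{x:\min_ig_i(x)>\la^2/4\}.\]
By \eqref{rho}, Lemma \ref{sparse} applies to each $g_i$, with $h=f_i\rho\one_{\mathcal G}$.

Let $R_0=\la^{-5}L$, and let $Y\subset\Omega$ be a finite set whose points are more than $R_0$ apart. We have $g_1\gtrsim\la^2$ on $B_1(y)$ for each $y\in Y$, because $w$ is essentially constant at unit scale. Lemma \ref{sparse} with $R=b=1$ and $S=R_0$ gives
\[\la^2\,\#Y\lesssim1+\la^{5/2}\,\#Y.\]
Hence $\#Y\leq\la^{-3}$. We fix a maximal such $Y$, so that the balls $B_{R_0}(y)$, $y\in Y$, cover $\Omega$.

Let $I$ be a large integer, and define $R_{j+1}=R_j^{2n+1}$. For each $y\in Y$ there is an index $0\leq j<I$ such that
\begin{equation}\label{slowgrowth}
\#(Y\cap B_{R_{j+1}}(y))\leq\la^{-3/I}\,\#(Y\cap B_{R_j}(y)).
\end{equation}
Among the points $y\in Y$ that satisfy \eqref{slowgrowth} for a given $j$, choose a maximal subset $Z_j$ for which the balls $B_{R_j}(z)$, $z\in Z_j$, are disjoint. Then $\Omega$ is the union of the sets
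\[\Omega_j:=\Omega\cap\bigcup_{z\in Z_j}B_{3R_j}(z),\qquad0\leq j<I.\]

Fix $j$, and write $R=R_j$ and $S=R_{j+1}/4$. If $z,z'\in Z_j$ and $|z-z'|\leq S$, then $B_R(z')\subset B_{2S}(z)\subset B_{R_{j+1}}(z')$. By \eqref{slowgrowth}, the ball $B_R(z')$ contains at least the fraction $\la^{3/I}$ of $Y\cap B_{2S}(z)$. These balls are disjoint, so $\#(Z_j\cap B_S(z))\leq\la^{-3/I}$. Let
\[W(x)=\sum_{z\in Z_j}\omega\Big(\frac{x-z}R\Big),\]
so that $W\geq1$ on $\Omega_j$. Since $\#Z_j\leq R$ and $L\leq R$, Lemma \ref{sparse} gives
\begin{equation}\label{flux}
\|Wg_i\|_1\lesssim\la^{-3/I}R.
\end{equation}

For $\xi,\eta\in E_i$, convexity places $\psi(\xi)-\psi(\eta)$ between $\langle\nabla\psi(\eta),\xi-\eta\rangle$ and $\langle\nabla\psi(\xi),\xi-\eta\rangle$. Thus $g_i$ has spectrum in $\{|\zeta|\leq C,\ |\langle\nu_i,\zeta\rangle|\leq\gamma|\zeta|\}$, and $Wg_i$ has spectrum in the $R^{-1}$-neighborhood of this set. Make a linear change of variables after which the $i$-th frequency coordinate is $\langle\nu_i,\zeta\rangle$, for $1\leq i\leq k$. This can be done so that the map and its inverse are bounded in terms of $\vartheta$. If $\gamma$ is small in terms of $\eps$ and $\vartheta$, then Lemma \ref{LW} applies to the functions $Wg_i$ at a scale comparable to $R$. With \eqref{flux}, it yields
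\[\la^{\frac{2k}{k-1}}|\Omega_j|\lesssim R^{\eps}\la^{-\frac{3k}{(k-1)I}}\leq\la^{-\eps(2n+7)(2n+1)^I-\frac6I}.\]
Choose first $I$ large and then $\eps$ small, in terms of $q_0-\frac{2k}{k-1}$. Summing over $j$ proves \eqref{level}.
\end{proof}

\section{Uniform extension estimates}\label{sec:proof}

\subsection{Induction over all convex bodies}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{covariance}, we may assume that $K$ is normalized and that $|f|\leq1$. Then $|\widehat{f\mu_K}|\lesssim1$, so we may also assume that
\[2+\tfrac4n<q\leq\tfrac2\alpha.\]
In this range, $q\leq4$ and $0<\alpha q-1\leq1$. Set
\[k=\lceil n/2\rceil+1,\qquad m=k-2.\]
Then $k\leq n$, $m\geq1$ and $q>\frac{2k}{k-1}$. Implicit constants may now depend on $q$. We let $\delta>0$ be a small number, to be fixed at the end, and write $C_\delta$ for constants that may also depend on $\delta$. For $R\geq1/\delta$, let $w_R=w(\cdot/R)$ and
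\[\mathcal A_R:=\sup\int_{\R^n}|\widehat{f\mu_K}|^q\,w_R\d x,\]
where the supremum is over all normalized $K$ and all $|f|\leq1$. This quantity is finite, and we will bound it independently of $R$. By \S\ref{sec:graphs}, it suffices to estimate $F=\mathcal Tf$. Here $\psi$ is admissible, $K$ lies in its epigraph, and $|f|\leq\one_E$ for a set $E\subset U$ that parametrizes one of the $2n$ pieces of $\partial K$.

{\bf Step 1: Decomposition.}
Let $O_l$ and $P_l$ be given by Corollary \ref{caps} with $t=C_1\delta$, where $C_1=C_1(n)$ is determined in Step 2. Let $F_l$ be the part of $F$ that comes from $\partial K\cap O_l$. Apply Proposition \ref{broad} with $\vartheta=\delta^{k-1}$, and decrease $\gamma$ if necessary so that $\gamma\leq\delta$.

Partition $E$ into at most $C_\delta$ Borel sets $a$, called atoms, with two properties. On each atom, $\nabla\psi$ varies by at most $\gamma$. The graph over each atom is either contained in or disjoint from each $O_l$. Let $v_a$ be one of the values of $\nabla\psi$ on $a$, and put $g_a=\mathcal I(f\one_a)$. Call a $k$-tuple of atoms {\it transverse} if the wedge product of the vectors $(-v_a,1)$ has norm at least $\vartheta$. Define
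\[\Br(x):=\max_{(a_1,\dots,a_k)\text{ transverse}}\ \min_i\,g_{a_i}(x)^{1/2},\]
with $\Br=0$ if there is no transverse tuple. By Proposition \ref{broad},
\begin{equation}\label{Br}
\int_{\R^n}\Br^q\leq C_\delta.
\end{equation}

Fix $x\in\R^n$ and let $\omega_x=\omega(\delta(\cdot-x))$. Call $a$ {\it significant} if $g_a(x)^{1/2}>\Br(x)$. The function $\mathcal T(f\one_a)$ has spectrum in a ball of radius $O(1)$, and so
\[|\mathcal T(f\one_a)(y)|^2\lesssim g_a(y)\leq(1+|x-y|)^{n+1}g_a(x).\]
Let $F'$ and $F_l'$ be the parts of $F$ and $F_l$ that come from significant atoms. The last bound shows that
\begin{equation}\label{errors}
\|\omega_x(F-F')\|_q+\sum_l\|\omega_x(F_l-F_l')\|_q\leq C_\delta\Br(x).
\end{equation}

No $k$ significant atoms are transverse. Suppose that there is at least one significant atom. Select slopes $v_a$ of significant atoms one at a time, each at distance more than $\delta$ from the affine span of those already selected. Any $k$ slopes selected in this way would give a transverse tuple, so the process stops after at most $k-1$ selections. Hence there is an affine $m$-plane $V\subset\R^{n-1}$, through a point $v_0\in B_{\sqrt n}$, such that $\dist(\nabla\psi,V)\leq2\delta$ on all significant atoms.

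{\bf Step 2: Decoupling.}
Choose orthonormal coordinates $\xi=(\xi',\xi'')\in\R^m\times\R^{n-1-m}$ in which $V=v_0+\R^m\times\{0\}$. Define
\begin{gather*}
\psi_0(\xi)=\psi(\xi)-\langle v_0,\xi\rangle,\qquad\vphi(\xi')=\min_{|\xi''|\leq n}\psi_0(\xi',\xi''),\\
\pi(\xi,\tau)=(\xi',\tau-\langle v_0,\xi\rangle).
\end{gather*}
The function $\vphi$ is convex and $2\sqrt n$-Lipschitz, and $\pi(K)$ lies in its epigraph. On significant atoms we have $|\nabla_{\xi''}\psi_0|\leq2\delta$, so convexity gives
\[0\leq\psi_0(\xi)-\vphi(\xi')\leq4n\delta.\]
It follows that $\omega_xF'$ has spectrum in $\pi^{-1}(\mathcal N)$, where $\mathcal N$ is the set from Theorem \ref{comparison} for a suitable $A=A(n)$. Let $\theta_j$ and $T_j$ be as in Proposition \ref{decoupling}.

Let $\ell_j$ be the supporting affine function in the definition of $\theta_j$. The affine function
\[(\xi,\tau)\mapsto\tau-\langle v_0,\xi\rangle-\ell_j(\xi')\]
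is nonnegative on $K$, its gradient has length between $1$ and $O(1)$, and it is $O(\delta)$ on $\pi^{-1}(\theta_j)+B_\delta$. Therefore $K\cap(\pi^{-1}(\theta_j)+B_\delta)$ lies in a cap of width $C_1\delta$, where $C_1$ depends only on $n$. It thus lies in some $O_{l(j)}$. Since $\omega_x$ has spectrum in $B_{\delta/4}$, we conclude that
\[T_j(\omega_xF')=T_j(\omega_xF'_{l(j)}).\]
Apply Proposition \ref{decoupling}(b), group the indices $j$ according to the value of $l(j)$, and apply Proposition \ref{decoupling}(a) to each group. This gives
\[\|\omega_xF'\|_q^q\lesssim\mathcal D\sum_l\|\omega_xF_l'\|_q^q,\qquad\mathcal D:=\delta^{-\frac{(2m-1)(q-2)}4}\big(\log\tfrac1\delta\big)^2.\]
The same inequality is trivial if there are no significant atoms. In view of \eqref{errors}, for every $x\in\R^n$,
\[\|\omega_xF\|_q^q\lesssim\mathcal D\sum_l\|\omega_xF_l\|_q^q+C_\delta\Br(x)^q.\]
The functions $F_l$ do not depend on $x$. Since $R\geq1/\delta$, we have $\delta^n\int\omega_x(y)^qw_R(x)\d x\simeq w_R(y)$. Integrating against $\delta^nw_R(x)\d x$ and using \eqref{Br}, we arrive at
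\begin{equation}\label{recursion}
\int|F|^qw_R\lesssim\mathcal D\sum_l\int|F_l|^qw_R+C_\delta.
\end{equation}

{\bf Step 3: Rescaling.}
Inside the open set $O_l$, the boundaries of $K$ and $P_l$ coincide, and so do their affine surface measures. Write $P_l=y_l+\Lambda_lK_l$, with $\Lambda_l$ linear and $K_l$ normalized. Then $|\det\Lambda_l|\lesssim|P_l|$, and $\|\Lambda_l\|\leq n$ because $P_l\subset B_n$. By \eqref{covariance}, there is a function $f_l$ on $\partial K_l$, with $|f_l|\leq1$, such that
\[|F_l(x)|=|\det\Lambda_l|^\alpha\,|\widehat{f_l\mu_{K_l}}(\Lambda_l^Tx)|.\]
Since $w_R(x)\lesssim w_R(\Lambda_l^Tx)$, a change of variables gives
\[\int|F_l|^qw_R\lesssim|P_l|^{\alpha q-1}\mathcal A_R.\]
Estimate \eqref{capsum} with $a=\alpha q-1$ reads
\[\sum_l|P_l|^{\alpha q-1}\lesssim\delta^{\frac{(n-1)(q-2)}2-1}\log\tfrac1\delta.\]
Insert these bounds into \eqref{recursion}, sum over the $2n$ pieces of $\partial K$, and take the supremum over $K$ and $f$. We obtain
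\[\mathcal A_R\leq C\delta^{\varsigma}\big(\log\tfrac1\delta\big)^3\mathcal A_R+C_\delta,\qquad\varsigma:=\frac{q-2}2\Big(n-m-\frac12\Big)-1,\]
with $C$ independent of $\delta$ and $R$. Now $n-m-\frac12=\lfloor\frac n2\rfloor+\frac12\geq\frac n2$, and hence
\[\varsigma\geq\frac{n(q-2)}4-1>0.\]
Fix $\delta$ so small that the coefficient of $\mathcal A_R$ is at most $\frac12$. Since $\mathcal A_R$ is finite, $\mathcal A_R\leq2C_\delta$. The theorem follows by monotone convergence as $R\to\infty$.
\end{proof}

\subsection{Some consequences}

\begin{proof}[Proof of Corollary \ref{dispersive}]
Let $K$ be the closure of $\{(\xi,\tau):\xi\in\Omega,\ \psi(\xi)\leq\tau\leq2h\}$, so that $|K|\leq2h|\Omega|$. On the graph of $\psi$ we have $\d\mu_K=\rho\d\xi$ with $\rho\geq1$. Apply Theorem \ref{main} to the function that equals $f/\rho$ on this graph and vanishes on the rest of $\partial K$.
\end{proof}

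\noindent Interpolation with the trivial bound $L^1(\mu_K)\to L^\infty(\R^n)$ gives estimates for unbounded data.

\begin{cor}
Let $n\geq3$, $1<s\leq\infty$ and $q>\frac{2(n+2)}ns'$. For every convex body $K\subset\R^n$,
\[\|\widehat{f\mu_K}\|_{L^q(\R^n)}\lesssim_{s,q}|K|^{\frac\alpha{s'}-\frac1q}\|f\|_{L^s(\mu_K)}.\]
\end{cor}

\noindent By duality, Theorem \ref{main} is equivalent to the following uniform restriction theorem.

\begin{cor}
Let $n\geq3$ and $1\leq p<\frac{2(n+2)}{n+4}$. For every convex body $K\subset\R^n$ and every Schwartz function $g$,
\[\int_{\partial K}|\widehat g|\d\mu_K\lesssim_p|K|^{\alpha-\frac1{p'}}\|g\|_{L^p(\R^n)}.\]
\end{cor}

\begin{thebibliography}{99}

\bibitem{AFM} S. Arya, G. D. da Fonseca and D. M. Mount,
{\it On the combinatorial complexity of approximating polytopes.}
Discrete Comput. Geom. {\bf 58} (2017), 849--870.

\bibitem{AH} D. Azagra and P. Haj\l asz,
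{\it Lusin-type properties of convex functions and convex bodies.}
J. Geom. Anal. {\bf 31} (2021), 11685--11701.

\bibitem{BL} I. B\'ar\'any and D. G. Larman,
{\it Convex bodies, economic cap coverings, random polytopes.}
Mathematika {\bf 35} (1988), 274--291.

\bibitem{Be} I. Bejenaru,
{\it The multilinear restriction estimate: a short proof and a refinement.}
Math. Res. Lett. {\bf 24} (2017), 1585--1603.

\bibitem{BCT} J. Bennett, A. Carbery and T. Tao,
{\it On the multilinear restriction and Kakeya conjectures.}
Acta Math. {\bf 196} (2006), 261--302.

\bibitem{BG} J. Bourgain and L. Guth,
{\it Bounds on oscillatory integral operators based on multilinear estimates.}
Geom. Funct. Anal. {\bf 21} (2011), 1239--1295.

\bibitem{CKZ} A. Carbery, C. Kenig and S. Ziesler,
{\it Restriction for flat surfaces of revolution in $\R^3$.}
Proc. Amer. Math. Soc. {\bf 135} (2007), 1905--1914.

\bibitem{CKZ2} A. Carbery, C. Kenig and S. Ziesler,
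{\it Restriction for homogeneous polynomial surfaces in $\R^3$.}
Trans. Amer. Math. Soc. {\bf 365} (2013), 2367--2407.

\bibitem{CZ} A. Carbery and S. Ziesler,
{\it Restriction and decay for flat hypersurfaces.}
Publ. Mat. {\bf 46} (2002), 405--434.

\bibitem{Du} R. M. Dudley,
{\it Metric entropy of some classes of sets with differentiable boundaries.}
J. Approx. Theory {\bf 10} (1974), 227--236.

\bibitem{ELR} G. Ewald, D. G. Larman and C. A. Rogers,
{\it The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space.}
Mathematika {\bf 17} (1970), 1--20.

\bibitem{Fo} D. Foschi,
{\it Maximizers for the Strichartz inequality.}
J. Eur. Math. Soc. {\bf 9} (2007), 739--774.

\bibitem{Fr} M. Fraccaroli,
{\it Uniform Fourier restriction for convex curves.}
arXiv:2111.06874.

\bibitem{Gu15} L. Guth,
{\it A short proof of the multilinear Kakeya inequality.}
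Math. Proc. Cambridge Philos. Soc. {\bf 158} (2015), 147--153.

\bibitem{Gu18} L. Guth,
{\it Restriction estimates using polynomial partitioning II.}
Acta Math. {\bf 221} (2018), 81--142.

\bibitem{Ob04} D. M. Oberlin,
{\it A uniform Fourier restriction theorem for surfaces in $\R^3$.}
Proc. Amer. Math. Soc. {\bf 132} (2004), 1195--1199.

\bibitem{Ob12} D. M. Oberlin,
{\it A uniform Fourier restriction theorem for surfaces in $\R^d$.}
Proc. Amer. Math. Soc. {\bf 140} (2012), 263--265.

\bibitem{OQ} D. Oliveira e Silva and R. Quilodr\'an,
{\it On extremizers for Strichartz estimates for higher order Schr\"odinger equations.}
Trans. Amer. Math. Soc. {\bf 370} (2018), 6871--6907.

\bibitem{OAI} OpenAI,
{\it Diagonal Fourier extension for positively curved surfaces in three dimensions.}
Preprint, 2026. Available at github.com/openai/math.

\bibitem{Sc} R. Schneider,
{\it Convex Bodies: The Brunn--Minkowski Theory.}
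Second edition, Cambridge Univ. Press, 2014.

\bibitem{SW} C. Sch\"utt and E. Werner,
{\it The convex floating body.}
Math. Scand. {\bf 66} (1990), 275--290.

\bibitem{SZ} A. Seeger and S. Ziesler,
{\it Riesz means associated with convex domains in the plane.}
Math. Z. {\bf 236} (2001), 643--676.

\bibitem{Sh} B. Shayya,
{\it Affine restriction for radial surfaces.}
Math. Z. {\bf 262} (2009), 41--55.

\bibitem{Sj} P. Sj\"olin,
{\it Fourier multipliers and estimates of the Fourier transform of measures carried by smooth curves in $\R^2$.}
Studia Math. {\bf 51} (1974), 169--182.

\bibitem{St} B. Stovall,
{\it Linear and bilinear restriction to certain rotationally symmetric hypersurfaces.}
Trans. Amer. Math. Soc. {\bf 369} (2017), 4093--4117.

\bibitem{T99} T. Tao,
{\it The Bochner--Riesz conjecture implies the restriction conjecture.}
Duke Math. J. {\bf 96} (1999), 363--375.

\bibitem{T03} T. Tao,
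{\it A sharp bilinear restriction estimate for paraboloids.}
Geom. Funct. Anal. {\bf 13} (2003), 1359--1384.

\bibitem{Vi} C. Villani,
{\it Topics in Optimal Transportation.}
Graduate Studies in Mathematics {\bf 58}, Amer. Math. Soc., 2003.

\end{thebibliography}
\end{document}
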